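\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Kawamata--Viehweg vanishing for Fano contractions]{On Kawamata--Viehweg vanishing for Fano contractions of smooth varieties in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
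\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}

\begin{document}

\begin{abstract}
We prove the relative Kawamata--Viehweg vanishing theorem, with an arbitrary log canonical boundary, for every Fano contraction of a smooth $n$-fold whose characteristic exceeds a bound depending only on $n$. This covers all Mori fiber spaces and all $K$-negative birational contractions with smooth total space. We also show that the fibers of these contractions are bounded.
\end{abstract}

\maketitle

\section{Introduction}
The minimal model program applies Kawamata--Viehweg vanishing above all to \emph{Fano contractions}: projective morphisms $f\colon X\to Z$ with $f_*\sO_X=\sO_Z$ and $-K_X$ $f$-ample. In characteristic $p>0$, vanishing can fail for these even if $X$ is smooth. Totaro \cite{Tot19} found smooth Fano varieties of dimension $2p-1$ violating Kodaira vanishing for all $p\geq3$, as well as birational Fano contractions of smooth varieties whose targets are not Cohen--Macaulay. See also \cite{WW}. The dimensions of these examples grow with $p$, so one hopes for vanishing when $p$ is large compared with the dimension.

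This is known in low dimensions. For log del Pezzo surfaces, see \cite{CTW,ABL}. For smooth Fano threefolds and del Pezzo fibrations, see Patakfalvi--Waldron \cite{PW}, Kawakami \cite{Kaw}, Kawakami--Tanaka \cite{KT}, and Tanaka \cite{Tan}. Bernasconi--Koll\'ar \cite{BK} treated threefold contractions, and Jiang \cite{Jia} recently treated projective threefolds of Fano type in large characteristic. These works rest on classification or on the minimal model program in dimension at most three.

Our main result holds in every dimension and over every base.

\begin{thm}[Theorem \ref{KVV}]\label{introKVV}
For every $n$ there is an integer $p(n)$ with the following property. Let $f\colon X\to Z$ be a Fano contraction from a smooth $n$-fold over an algebraically closed field of characteristic $p>p(n)$. Let $\Delta\geq0$ be a $\Q$-divisor and $D$ be a Cartier divisor on $X$. Assume that either
\begin{enumerate}
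\item $(X,\Delta)$ is log canonical and $D-(K_X+\Delta)$ is $f$-ample, or
\item $(X,\Delta)$ is klt and has a log resolution, and $D-(K_X+\Delta)$ is $f$-nef and $f$-big.
\end{enumerate}
Then $R^if_*\sO_X(D)=0$ for all $i>0$.
\end{thm}

The bound does not depend on $D$, on $\Delta$, or on the relative Picard number. On the way, we obtain the following description of the contraction.

\begin{thm}[Theorems \ref{GFR} and \ref{bounded}]\label{introGFR}
Let $f\colon X\to Z$ be as in Theorem \ref{introKVV}. Then $X$ is globally $F$-regular over every affine open subset of $Z$. In particular, $Z$ is strongly $F$-regular and Cohen--Macaulay. The scheme-theoretic closed fibers of all such $f$ form a bounded family over $\Z$.
\end{thm}

Finally, we deduce global vanishing. In large characteristic, this extends the theorems of \cite{PW,Kaw} on smooth del Pezzo fibrations to all dimensions.

\begin{thm}[Corollary \ref{global}]
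Let $f\colon X\to Z$ be a Mori fiber space from a smooth projective $n$-fold to a curve, in characteristic $p>p(n)$. For every nef Cartier divisor $D$, we have $H^i(X,\sO_X(-D))=0$ for all $i$ less than the numerical dimension $\nu(X,D)$.
\end{thm}

We do not compute $p(n)$, and our proof does not treat singular $X$.

There are two difficulties. The first is that no bound on the fibers is available at the outset. We construct an ideal that is very singular at a given point but has bounded degree. It can be principalized in large characteristic, and a Frobenius splitting lifts from one of its log canonical centers. Only afterwards do we bound the fibers, by a determinant argument with this splitting.

The second is that Theorem \ref{introGFR} does not give Theorem \ref{introKVV} by the usual splitting argument \cite{SS10}. The pairs $(X,\Delta)$ are unbounded, and they need not be $F$-pure however large $p$ is; consider the cone in $\A^3$ over a supersingular cubic. We therefore embed the germ of $X$ along a fiber in a rigid germ of bounded dimension. Rigid germs turn out to be reductions of varieties in characteristic zero, and $\Delta$ extends to the rigid germ up to a small ample error.

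Several ideas are borrowed. Section 3 adapts Demailly's concentration of singularities \cite{Dem96}, using test ideals as in \cite{Mus13} and separation of jets as in \cite{MS14}. The lifting in Section 4 follows \cite{Sch14,HX15}, and the use of boundedness to obtain liftability follows \cite{CTW}. Lemma \ref{AR} is the derived Brian\c{c}on--Skoda argument of \cite{MMRS}. Lemma \ref{determinacy} is a Newton iteration in the manner of \cite{Elk73}. Lemma \ref{extension} is a Frobenius version of Siu's induction \cite{Siu98}; compare \cite{dFH} in characteristic zero.

\begin{notation}
Unless stated otherwise, varieties are defined over an algebraically closed field $k$ of characteristic $p>0$, and $q=p^e$. From now on, the source $X$ of a Fano contraction is smooth, $n=\dim X$, and $L=-K_X$. We abbreviate $H^i(X,\sO_X(D))$ to $H^i(X,D)$. We write $\Tr^e\colon F^e_*\omega_X\to\omega_X$ for the trace of Frobenius and for its twists by line bundles. For an ideal $\fa$, we write $\fa^{[q]}$ for its Frobenius power and $\overline{\fa}$ for its integral closure. Log canonicity is defined using all divisors over $X$.
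\end{notation}

\section{Preliminaries}
A normal scheme $X$ is \emph{$F$-split} if $\sO_X\to F_*\sO_X$ splits. It is \emph{globally $F$-regular} if, for every effective divisor $E$, the map $\sO_X\to F^e_*\sO_X(E)$ splits for $e\gg0$. For smooth $X$, splittings of this map correspond to sections of $(1-q)K_X-E$ of trace $1$.

\begin{lem}\label{split}
Let $X\to Z$ be a Fano contraction with $Z$ affine, or its base change to the completion of $Z$ at a closed point. If $X$ is $F$-split, then it is globally $F$-regular, and $H^i(X,N)=0$ for all nef $N$ and $i>0$.
\end{lem}
\begin{proof}
Let $E\geq0$. As $X$ is regular, $F^e_*\sO_X((q-1)L-E)\to\sO_X$ is surjective for some $e$. After twisting by $(q'-1)L$ with $q'=p^{e'}\gg0$, it is surjective on global sections. So a section of $(q'-1)L$ of trace $1$ comes from a section of $(qq'-1)L-E$.

The splitting and Serre vanishing show that ample divisors have no higher cohomology. If $E$ is ample and effective, then $\sO_X(N)$ is a summand of some $F^e_*\sO_X(qN+E)$.
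\end{proof}

\begin{lem}\label{birsplit}
Let $\pi\colon Y\to X$ be a projective birational morphism with $X$ regular and $Y$ normal. If $0\leq N\leq K_{Y/X}$, then $\sO_X\to R\pi_*\sO_Y(N)$ splits.
\end{lem}
\begin{proof}
Compose with $R\pi_*\sO_Y(N)\to R\pi_*\omega_{Y/X}\to\sO_X$. The result is generically the identity.
\end{proof}

\begin{thm}[{\cite{DI}, \cite[Proposition 3.6, Corollary 3.8]{Har98}}]\label{Hara}
Let $Y$ be a smooth variety of dimension $d<p$, projective over an affine variety. Let $E$ be a simple normal crossing (snc) divisor and $M$ be an ample $\Q$-divisor whose fractional part is supported in $E$. Put $H^{i,j}(M)=H^j(Y,\Omega^i_Y(\log E)(\lceil M\rceil-E))$.
\begin{enumerate}
\item If $(Y,E)$ lifts to $W_2(k)$, then $H^{i,j}(M)=0$ for $i+j>d$.
\item If $H^{i,j}(M)=0$ for $i+j=d+1$, and $H^{i,j}(pM)=0$ for $i+j=d$ and $j>0$, then $\Tr\colon H^0(Y,K_Y+\lceil pM\rceil)\to H^0(Y,K_Y+\lceil M\rceil)$ is surjective.
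\end{enumerate}
\end{thm}

Assertion (1) also holds when $M$ is defined only after completing the base at a closed point. Indeed, its proof uses Serre vanishing and $\sO_Y$-linear quasi-isomorphisms for Frobenius pushforwards of logarithmic de Rham complexes, and these commute with completion.

\begin{thm}[{\cite{Zhu17}}]\label{Zhu}
Let $\fa$ be an ideal on a smooth variety $X$, cosupported at one point. Then $\lct(\fa)$ depends only on $\dim X$ and the scheme $V(\fa)$. If $X'\subset X$ is a smooth subvariety through the point, then $\lct(\fa)\geq\lct(\fa\sO_{X'})$.
\end{thm}

In particular, $\lct$ makes sense for ideals of finite colength in a power series ring, and it satisfies the same inequality there.

A collection of closed subschemes of $\PP^N$, over varying algebraically closed fields, is \emph{bounded} if they are defined by equations of bounded degree. Equivalently, they are geometric fibers of one family whose base is of finite type over $\Z$. The \emph{degree} of a reduced scheme is the sum of the degrees of its irreducible components. Reduced schemes of bounded degree are bounded \cite{Kle}. By generic flatness and Noetherian induction, intersections and scheme-theoretic images under projections preserve boundedness.

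\begin{lem}\label{uniformHara}
Consider a bounded family of projective snc pairs $(S,\sum D_j)$ with divisors $\Delta=\sum\delta_jD_j$. Assume that the $\delta_j$ lie in a finite subset of $\Q_{<1}$ and that $-(K_S+\Delta)$ is ample. For all members of sufficiently large characteristic and all $e>0$, the map
\[
\Tr^e\colon H^0(S,(1-q)K_S-\lfloor q\Delta\rfloor)\to H^0(S,-\lfloor\Delta\rfloor)
\]
is surjective.
\end{lem}
\begin{proof}
Put $M=-(K_S+\Delta)$. After stratifying the base and discarding finitely many primes, we may assume that the base is smooth over $\Z$, the family is relatively snc, and $M$ is relatively ample. Then every member lifts to $W_2(k)$. Relative Serre vanishing gives $m_0$ such that $H^{i,j}(mM)=0$ on all members for $j>0$ and $m\geq m_0$. For $p>\max\{m_0,\dim S\}$, apply Theorem \ref{Hara} to $M,pM,\dots,p^{e-1}M$.
\end{proof}

\begin{lem}\label{principalization}
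Consider a bounded family of subschemes $T\subsetneq\PP^N$. Every member of sufficiently large characteristic admits blow-ups $P_m\to\cdots\to P_0=\PP^N$, with smooth centers $C_i\subset P_i$ and exceptional divisors $E_{i+1}$, such that the following hold.
\begin{enumerate}
\item Each $C_i$ has simple normal crossings with the exceptional locus of $P_i\to P_0$.
\item If $I_0=I_T$ and $I_{i+1}=I_i\sO_{P_{i+1}}(E_{i+1})$, then $C_i\subset V(I_i)$ and $I_m=\sO_{P_m}$.
\item Writing also $E_i$ for the total transform on $P_m$, the sheaf $\sO(t)(-\sum g_iE_i)$ is very ample for some integers $t\geq g_i\geq1$.
\end{enumerate}
The numbers $m$ and $t$ are bounded, and so are the varieties $P_m$ embedded as in (3).
\end{lem}
\begin{proof}
In characteristic zero, (1) and (2) are order reduction for the marked ideal $(I_T,1)$; see \cite[Theorem 3.69]{Kol07}. Apply this at each generic point of characteristic zero of the base, and spread out. Discard the primes over which the other components lie, and conclude by Noetherian induction.
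\end{proof}

In the next lemma, $X$ itself is not assumed to be bounded.

\begin{lem}\label{thickening}
Fix $n,N,d,j$. Let $X\subset\PP^N$ be a smooth locally closed $n$-fold with $\sO_X(1)\simeq\omega_X^{-h}$ for some $h>0$. Let $W\subset X$ be a reduced projective subscheme of degree at most $d$. Then there is a subscheme $\Theta\subset X$ supported on $W$, with $I_\Theta\subset I_W^j$, which belongs to a bounded family depending only on $n,N,d,j$.
\end{lem}
\begin{proof}
Put $m=nj$ and $I_\Theta=\bigcap_{y\in W}\fm_y^m$, where $y$ runs over closed points. This is the symbolic power $I_W^{(m)}$ by \cite{EH}, and $I_W^{(nj)}\subset I_W^j$ by \cite{HH}.

Let $\Theta'\subset W\times X$ be defined by the $m$-th power of the ideal of the diagonal copy of $W$. It is finite and flat over $W$, of degree $\rho=\binom{n+m-1}{n}$, and its image in $\PP^N$ is $\Theta$. Forms of degree $m$ surject onto each fiber of $\Theta'$ and cut it out. So they define a map from $W$ to a fixed Grassmannian, and $\Theta'$ is the pullback of the zero scheme of the tautological family of forms.

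The corresponding quotient bundle on $W$ is filtered by the sheaves $(\Sym^i\Omega_X)(m)|_W$ for $0\leq i<m$. Its determinant is $\sO_W(\rho m)\otimes\omega_X^{\sigma}$ with $\sigma\geq0$. Hence the graph of the map has degree at most $(1+\rho m)^nd$. Thus the graph, $\Theta'$, and $\Theta$ are bounded.
\end{proof}

\section{Singular ideals of bounded degree}
In this section, $f\colon X\to Z=\Spec R$ is a Fano contraction with $\dim Z>0$, and $p$ is arbitrary. Let $B=bL$ be very ample, let $x\in X$ be a closed point, and put $z=f(x)$. For $a\geq1$, put $\ell(a)=\binom{n+a-1}{n}$.

\begin{lem}\label{ideal}
There is an ideal $\fb=\fb(x,a)$ with the following properties.
\begin{enumerate}
\item $\fm_z^a\sO_X\subset\fb\subset\fm_x^a$.
\item $\fb((n+1)B)$ is globally generated.
\item $H^0(X,\fb^q(qB))$ has codimension at most $\ell(a)q^n$ in $H^0(X,qB)$.
\end{enumerate}
\end{lem}
\begin{proof}
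Let $\fa_e$ be the base ideal of $H^0(X,(\fm_x^a)^{[q]}(qB))$. Let $\fb_e$ be the smallest ideal with $\fa_e\subset\fb_e^{[q]}$. Equivalently, $\fb_e\omega_X=\Tr^e(F^e_*(\fa_e\omega_X))$; see \cite{BMS}. Since $\fa_e^{[p]}\subset\fa_{e+1}$, the ideals $\fb_e$ increase. Let $\fb$ be their stable value.

We have $\fm_z^a\sO_X\subset\fb_0$ and $\fb_e\subset\fm_x^a$, which gives (1). The ideal $(\fm_x^a)^{[q]}$ has colength $\ell(a)q^n$ and $\fa_e\subset\fb^q$, which gives (3).

For $e\gg0$, the sheaf $\fb((n+1)B)$ is a quotient of a direct sum of copies of $\mathcal F=F^e_*(\omega_X(q(nB+L)))$. Serre vanishing gives $H^i(X,\mathcal F(-iB))=0$ for $1\leq i\leq n$ and $e\gg0$. So $\mathcal F$ is globally generated by Castelnuovo--Mumford regularity.
\end{proof}

\begin{lem}\label{degree}
Let $\pi\colon Y\to X$ be projective and birational, and let $G$ be an effective Cartier divisor on $Y$ lying over $z$. Let $t>0$ be an integer such that $A=t\pi^*B-G$ is ample and $\fb^t\sO_Y\subset\sO_Y(-G)$. Then
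\[
\sum_{i=0}^{n-1}G\cdot A^i\cdot(t\pi^*B)^{n-1-i}\leq n!\,t^n\ell(a).
\]
\end{lem}
\begin{proof}
Put $j=\lfloor q/t\rfloor$. For $q\gg0$, Serre vanishing shows that $H^0(X,qB)\to H^0(jG,q\pi^*B)$ is surjective. Its kernel contains $H^0(X,\fb^q(qB))$. Hence $h^0(jG,q\pi^*B)\leq\ell(a)q^n$.

Filter $\sO_{jG}(q\pi^*B)$ by the sheaves $\sO_G(uA+(q-ut)\pi^*B)$ for $0\leq u<j$. By Fujita vanishing on the projective scheme $G$, their higher cohomology has total dimension $O(q^{n-1})$. Summing their Euler characteristics gives
\[
h^0(jG,q\pi^*B)=\frac{j^n}{(n-1)!}\int_0^1G\cdot\bigl(sA+(1-s)t\pi^*B\bigr)^{n-1}ds+O(q^{n-1}).
\]
The integral is $1/n$ times the sum in the statement.
\end{proof}

\begin{cor}\label{support}
Put $W=V(\fb)_{\mathrm{red}}$ and $d(a)=n!(n+2)^n\ell(a)$. Then $W$ is projective, $\deg_BW\leq d(a)$, and $I_W^{d(a)}\subset\overline{\fb}$.
\end{cor}
\begin{proof}
By Lemma \ref{ideal}(1), $W\subset f^{-1}(z)$. Apply Lemma \ref{degree} to the normalized blow-up of $\fb$, with $\fb\sO_Y=\sO_Y(-G)$ and $t=n+2$. All coefficients of $G$ are at most $d(a)$, which gives the last assertion. Each $m$-dimensional component $W'$ of $W$ is the image of a component $G'$ of $G$, and $G'\cdot A^{n-1-m}\cdot(\pi^*B)^m\geq\deg_BW'$.
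\end{proof}

The number $d(a)$ does not depend on $b$. This allows us to bound $b$.

\begin{prop}\label{veryample}
There is an integer $b(n)>0$ such that $b(n)L$ is always very ample.
\end{prop}
\begin{proof}
Let $b$ be the least positive integer such that $B=bL$ is very ample, and put $a=4n(n+1)$. It suffices to show $b\leq d(a)$. Suppose otherwise. A projective subvariety of positive dimension has $B$-degree at least $b$. So every $\fb(x,a)$ has finite cosupport.

Let $x,y$ be closed points, possibly equal. Put $J=\fm_x\fm_y$, $\fc=\fb(x,a)\fb(y,a)$, and $M=(\lfloor b/2\rfloor+1)L$. Let $\pi$ be the blow-up of $\fc$, with exceptional Cartier divisor $E$. The divisor $2(n+1)\pi^*B-E$ is free and $\pi$-ample. Since $M-\frac12B$ is ample, so is $\pi^*M-\frac naE$. Hence, for $q\gg0$,
\[
H^1\bigl(X,\fc^{\lceil nq/a\rceil}(K_X+qM)\bigr)=0.
\]
The ideal $\fc^{\lceil nq/a\rceil}$ has finite colength and lies in $J^{nq}\subset J^{[q]}$. So the sections of $K_X+qM$ surject onto its restriction to $V(J^{[q]})$. Applying $\Tr^e$, we see that the sections of $K_X+M$ surject onto its restriction to $V(J)$. Thus $K_X+M=\lfloor b/2\rfloor L$ is very ample, contrary to the choice of $b$.
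\end{proof}

From now on, we put $B=b(n)L$, $h=(n+1)b(n)$, and $H=hL$. Thus $\fb(H)$ is globally generated. By general projection, $2n+2$ sections of $H$ give an immersion $X\to\PP^{2n+1}$.

\section{Global $F$-regularity of Fano contractions}

\begin{thm}\label{GFR}
Let $f\colon X\to Z=\Spec R$ be a Fano contraction. If $p$ is large in terms of $n$, then $X$ is globally $F$-regular. Consequently $R=H^0(X,\sO_X)$ is strongly $F$-regular, and hence Cohen--Macaulay.
\end{thm}
\begin{proof}
By Lemma \ref{split}, it suffices to show that $X$ is $F$-split. A splitting of $X\times\A^1$ induces one of $X$, so we may assume $\dim Z>0$. The image of $\Tr\colon H^0(X,(p-1)L)\to R$ is an ideal containing the image of every $\Tr^e$. So it is enough, for each closed point $z$, to find a section of some $(q-1)L$ whose trace does not vanish at $z$.

Choose $x\in f^{-1}(z)$, and put $a=2nh$ and $\fb=\fb(x,a)$. All bounds below depend only on $n$.

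\smallskip
\emph{Step 1: replacing $\fb$ by the ideal of a bounded scheme.}
General sections $s_0,\dots,s_n$ of $\fb(H)$ have no common zero on the blow-up of $\fb$, so they generate a reduction of $\fb$. Add $2n+2$ sections of $H$ to obtain an immersion $X\subset\PP^N$, where $N=3n+2$. By Corollary \ref{support} and Lemma \ref{thickening}, there is a bounded subscheme $\Theta\subset X$, supported on $V(\fb)$, with $I_\Theta\subset\overline{\fb}$. Then
\[
T=\Theta\cap\{s_0=\dots=s_n=0\}\subset\PP^N
\]
is bounded, and its ideal in $\sO_X$ has integral closure $\overline{\fb}$.

\smallskip
\emph{Step 2: a log resolution of $\fb$.}
Apply Lemma \ref{principalization} to $T$, and let $X_i\subset P_i$ be the strict transform of $X$. We work over an open subset of $\PP^N$ in which $X$ is closed. We claim that $X_i$ is smooth, that it is transversal to all strata of the exceptional divisor, and that $I_{X_i}\subset I_i$.

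This is clear for $i=0$. If it holds for $i$, then $C_i\subset X_i$. Locally there are coordinates in which $X_i$, $C_i$, and the exceptional components are all coordinate subspaces. The charts of the blow-up then give smoothness, transversality, and $I_{X_{i+1}}=I_{X_i}\sO(E_{i+1})\subset I_{i+1}$. This proves the claim.

Put $\pi\colon Y=X_m\to X$, $E=\sum E_i|_Y$, and $G=\sum g_iE_i|_Y$. Then $E$ has snc support and $I_T\sO_Y=\sO_Y(-E)$. Since $\fb$ has the same integral closure as $I_T\sO_X$, also $\fb\sO_Y=\sO_Y(-E)$. So $\pi^*H-E$ is nef. The divisor $A=t\pi^*H-G$ embeds $Y$ in a projective space of bounded dimension.

The coefficients of $E$, $G$, and $K_{Y/X}$ are bounded, because $m$ and $t$ are. As $G\leq tE$, Lemma \ref{degree} bounds $G\cdot A^{n-1}$. Hence the components of $E$ are bounded in number and in degree. By B\'ezout's theorem, so are its strata.

\smallskip
\emph{Step 3: a log canonical center.}
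Let $c$ be the largest number such that all coefficients of
\[
\Delta_Y=c(E+G/t)-K_{Y/X}
\]
are at most $1$. These coefficients lie in a finite set depending only on $n$. The pair $(X,\fb^c)$ is log canonical and $\fb\subset\fm_x^a$, so $c\leq n/a=1/(2h)$. Therefore
\[
-(K_Y+\Delta_Y)=c(\pi^*H-E)+\frac ctA+(1-2ch)\pi^*L
\]
is ample. Write $\Delta_Y=S_0+\Delta'$, where $S_0\neq0$ is the sum of the components of coefficient $1$. Let $S$ be a minimal stratum of $S_0$, and put $\Delta_S=\Delta'|_S$. Then $K_S+\Delta_S=(K_Y+\Delta_Y)|_S$. By Step 2, Lemma \ref{uniformHara} applies to the pairs $(S,\Delta_S)$.

\smallskip
\emph{Step 4: lifting the splitting.}
The divisor $N'=-\lfloor\Delta'\rfloor$ is effective and $\pi$-exceptional, and its support does not contain $S$. Put $L_e=(1-q)(K_Y+S_0)-\lfloor q\Delta'\rfloor$. Since the trace commutes with residues, there is a commutative diagram
\[
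\begin{array}{ccc}
H^0(Y,L_e)&\longrightarrow&H^0(S,(1-q)K_S-\lfloor q\Delta_S\rfloor)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
R=H^0(Y,N')&\longrightarrow&H^0(S,N'|_S).
\end{array}
\]
The top arrow is surjective for $e\gg0$ by Serre vanishing. The right arrow is surjective by Lemma \ref{uniformHara}. So there is $\varphi\in H^0(Y,L_e)$ such that $\Tr^e(\varphi)$ and $1$ have the same nonzero image in $H^0(S,N'|_S)$. As $S$ lies over $z$, this means $\Tr^e(\varphi)(z)=1$. As a rational section of $\omega_Y^{1-q}$, $\varphi$ has only $\pi$-exceptional poles. Thus $\varphi\in H^0(X,(q-1)L)$.
\end{proof}

\begin{cor}\label{unobstructed}
In Theorem \ref{GFR}, we have $H^i(X,T_X)=0$ for $i\geq2$.
\end{cor}
\begin{proof}
An $F$-split variety lifts to $W_2(k)$; see \cite{Zda}. Apply Theorem \ref{Hara}(1) to $T_X=\Omega_X^{n-1}(L)$.
\end{proof}

\begin{rem}
In Theorem \ref{GFR}, it is not enough that $-K_X$ be nef and big. Let $p\equiv2\pmod3$, and take $m\geq p$ with $m\equiv1\pmod3$. By Fedder's criterion, $x^3+y^3+z^3+w^m=0$ is not $F$-pure. Blowing up the singular point repeatedly gives a crepant resolution, which therefore is not $F$-split.
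\end{rem}

\section{Boundedness of fibers}
We keep the notation of Section 3 and assume that $p$ is large in terms of $n$. We say that $g\in H^0(X,mL)$ \emph{splits at $z$} if $m\leq p-1$ and $\Tr(g\psi)(z)\neq0$ for some $\psi\in H^0(X,(p-1-m)L)$. This is unaffected by shrinking $Z$ around $z$.

\begin{lem}\label{margin}
There is a constant $C=C(n)$ with the following property. If $g\in H^0(X,mL)$ has order at most $\mu$ at every closed point of $f^{-1}(z)$, with $m\geq0$ and $C(m+\mu+1)<p$, then $g$ splits at $z$.
\end{lem}
\begin{proof}
The sections that do not split at $z$ form a homogeneous ideal $J$ of $\bigoplus_{j\geq0}H^0(X,jL)$. By Theorem \ref{GFR}, $1\notin J$.

A nonzero $s\in H^0(X,H)$ defines a connection $\nabla$ on $\sO_X(L)$, with at most logarithmic poles along $s=0$, such that $\nabla s=0$; here we use $p\nmid h$. On $\sO_X(pL)$ it induces the canonical connection. Let $v$ be a section of the globally generated bundle $\Omega_X^{n-1}(nH)$. Then $\theta(g)=s\nabla g\wedge v$ is a regular section of $(m+(n+1)h-1)L$. Since the trace kills exact forms,
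\[
\Tr(\theta(g)\psi)=-\Tr\bigl(g\cdot s\nabla(\psi v)\bigr)
\]
for $\psi$ of complementary degree. Hence $\theta(J)\subset J$.

Suppose $g\in J$. If a section has order $j$ at a point, with $0<j<p$, then a suitable $\theta$ lowers this order to $j-1$. So for each $y\in f^{-1}(z)$, some element of $J$ of degree at most $m+(n+1)h\mu$ does not vanish at $y$. Take $h$-th powers and multiply by sections of $H$. We find that $J_d$ has no base point on the fiber, where $d=h(m+(n+1)h\mu+1)$.

Choose $g_0,\dots,g_n\in J_d$ with no common zero on the fiber, and shrink $Z$ so that they have none on $X$. If $p-1\geq(n+1)d$, their Koszul complex and Lemma \ref{split} give
\[
H^0(X,(p-1)L)=\sum_ig_iH^0(X,(p-1-d)L).
\]
Then $1\in J$, a contradiction.
\end{proof}

\begin{prop}\label{functions}
There are integers $a$ and $\gamma$, depending only on $n$, such that $\fb(x,a)^\gamma\subset\overline{\fm_z\sO_X}$.
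\end{prop}
\begin{proof}
Fix $\delta=\delta(n)\in(0,1)$ with $C(2h+2)\delta<1/2$, and put $\mu=\lfloor\delta p\rfloor$ and $\rho=\binom{\mu+n}{n}-n$. Fix $\gamma=\gamma(n)$ with $(\gamma+1)\rho>p^n$ for all large $p$. Put $\eta=\lfloor\mu/\gamma\rfloor$, and fix $a=a(n)$ with $a\eta\geq np$ for all large $p$. Let $\fb=\fb(x,a)$.

Take a finite-dimensional space of sections of $\mu H$ which generates $\mu$-jets everywhere. In it, the sections of order greater than $\mu$ at some point of the fiber form a closed cone of codimension at least $\rho$. So there is a $\rho$-dimensional subspace $V$ whose nonzero elements have order at most $\mu$ along the whole fiber.

Suppose that the proposition fails. Then there is a divisorial valuation $v$, centered in $f^{-1}(z)$, with $v(\fm_z)>\gamma v(\fb)$. Choose $s\in H^0(X,H)$ whose divisor is smooth and does not contain the center of $v$. Choose $u\in H^0(X,\fb(H))$ with $v(u/s)=v(\fb)$. By Lemma \ref{margin}, $s^{\gamma\eta}g$ splits at $z$ for every nonzero $g\in V$. So for a basis $g_1,\dots,g_\rho$ of $V$ there are sections $\psi_1,\dots,\psi_\rho$ such that the matrix $\bigl(\Tr(\psi_\alpha s^{\gamma\eta}g_\beta)(z)\bigr)$ is the identity.

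Consider the matrix over $k(X)$ with entries
\[
m_{(i,\alpha),(j,\beta)}=\Tr\bigl(\psi_\alpha s^{\gamma\eta}g_\beta\,(u/s)^{(j-i)\eta}\bigr),
\qquad 0\leq i,j\leq\gamma,\quad 1\leq\alpha,\beta\leq\rho.
\]
It is a Gram matrix for a pairing between $k(X)$-vector spaces of dimension $p^n$. Its size exceeds $p^n$, so its determinant is zero. On the other hand, the entries satisfy the following.
\begin{itemize}
\item The blocks with $i=j$ are congruent to the identity modulo $\fm_z$.
\item If $j>i$, the argument of $\Tr$ is regular on $X$ and lies in $\fm_x^{np}\subset\fm_x^{[p]}$ at $x$. So the entry lies in $R\cap\fm_x=\fm_z$.
\item If $j<i$, the argument is $(s/u)^p$ times a section that is regular at the center of $v$. So the entry has value at least $-v(\fb)$.
\end{itemize}
In each term of the determinant, the differences $j-i$ sum to zero. So the number of factors with $j<i$ is at most $\gamma$ times the number with $j>i$. Hence every term other than the diagonal one has positive value. The diagonal term has value zero, so the determinant is nonzero. This is a contradiction.
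\end{proof}

\begin{thm}\label{bounded}
For $p$ large in terms of $n$, the scheme-theoretic closed fibers of $n$-dimensional Fano contractions are bounded. Moreover, if $\dim Z>0$, then after shrinking $Z$ there are $t_1,\dots,t_n\in R$, whose only common zero is $z$, with the following property. For each $j$, the schemes
\[
V\bigl((t)^j\sO_X\bigr)\subset\PP^{2n+1}\times\Spec k[t]/(t)^j
\]
belong to a bounded family depending only on $n$ and $j$.
\end{thm}
\begin{proof}
Multiplying by $\A^1$, we may assume $\dim Z>0$. Let the $t_i$ generate a reduction of $\fm_z$ near $z$, and put $I=(t)\sO_X$. Take $\fb$ as in Proposition \ref{functions}. Then $W=V(\fb)_{\mathrm{red}}$ is the whole reduced fiber. By Corollary \ref{support}, it has bounded degree and $I_W^{\gamma d(a)}\subset\overline I$. The Brian\c{c}on--Skoda theorem gives $\overline{I^n}\subset I$, so $I_W^{jn\gamma d(a)}\subset I^j$.

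By Lemma \ref{thickening}, $V(I^j)$ lies in a bounded subscheme $\Theta\subset X$. The fiber, the scheme $V(I^j)$, and its embedding are all determined by elements of $H^0(\Theta,\sO_\Theta)$. So they are bounded.
\end{proof}

\section{Rigid germs}
In the first part of this section, $\kappa$ is an algebraically closed field of any characteristic.

\begin{defn}
A \emph{germ} is a regular integral closed subscheme $X\subset\PP^N_Q$, where $Q=\kappa[[t_1,\dots,t_d]]$. Put $\fn=(t)\subset Q$, $I=\fn\sO_X$, and $X_j=V(I^j)$. We write $\Omega_X$ for the locally free sheaf of continuous differentials over $\kappa$, and $T_X$ for its dual. The germ is \emph{Fano} if $\det T_X$ is ample, and \emph{rigid} if $H^i(X,T_X)=0$ for all $i>0$. It is \emph{algebraic} if it comes from a smooth variety projective over an \'etale neighborhood of $0\in\A^d$. Isomorphisms of germs need not be over $Q$.
\end{defn}

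The algebraic Fano germs are exactly the completions $X\times_Z\Spec\widehat{\sO}_{Z,z}$ of Fano contractions. Note that $\Omega_X|_{X_j}=\Omega_{X_{j+1}}|_{X_j}$.

\begin{lem}\label{AR}
Let $V$ be a vector bundle on a germ $X$.
\begin{enumerate}
\item If $H^i(X,V)=0$ for all $i>0$, then $H^i(X,I^{j+d}V)\to H^i(X,I^jV)$ is zero for all $i,j>0$.
\item If $H^i(X,V)=0$ for all $i>1$, then $H^1(X,V)$ is generated over $Q$ by $\dim H^1(X_{d+1},V|_{X_{d+1}})$ elements.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $I\neq0$. Let $\pi\colon Y\to X$ be its normalized blow-up, with $I\sO_Y=\sO_Y(-G)$. The $t_i$ define a morphism $Y\to\PP^{d-1}$. The ideal $\fn^j$ has a linear free resolution of length $d-1$. Pull it back from $\PP^{d-1}$ and twist. We get a resolution of $\sO_Y(-(j+d)G)$ whose $i$-th term is a sum of copies of $\sO_Y(-(d-i)G)$. Including each copy in $\sO_Y$ gives a map $\sO_Y(-(j+d)G)\to\sO_Y\otimes^{\mathbf L}_Q\fn^j$. By Lemma \ref{birsplit}, we obtain maps
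\[
I^{j+d}\to\sO_X\otimes^{\mathbf L}_Q\fn^j\to I^j.
\]
Their composite is the inclusion, since it is so generically.

Thus the map in (1) factors through $H^i(R\Gamma(X,V)\otimes^{\mathbf L}_Q\fn^j)$, which is zero. In (2), the case $j=1$ shows that the image of $H^1(X,I^{d+1}V)$ lies in $\fn H^1(X,V)$. So $H^1(X,V)/\fn H^1(X,V)$ is a subquotient of $H^1(X_{d+1},V|_{X_{d+1}})$.
\end{proof}

\begin{lem}\label{determinacy}
Let $X$ and $X'$ be germs of the same dimension over $Q$. If $X$ is rigid and $X_{2d+2}\simeq X'_{2d+2}$ over $Q$, then $X\simeq X'$.
\end{lem}
\begin{proof}
Let $j\geq2d+2$, and let $g\colon X_j\to X'$ be a $\kappa$-morphism that agrees with the given isomorphism on $X_2$. Its differential identifies $g^*T_{X'}$ with $T=T_X$ on $X_{j-1}$. So the obstruction to extending $g$ to $X_{2j-1}$ is a class $o\in H^1(I^jT/I^{2j-1}T)$.

Put $m=2(j-d)-1>j$. By Lemma \ref{AR}(1), the boundary of $o$ dies in $H^2(I^mT)$. So the image of $o$ in $H^1(I^jT/I^mT)$ comes from $H^1(I^jT)$. By the same lemma, it dies in $H^1(I^{j-d}T/I^mT)$. This last image is the obstruction to extending $g|_{X_{j-d}}$ to $X_m$, so that extension exists.

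Iterating, we get a morphism between the formal completions which is the given isomorphism on $X_2$. It is adic and a closed immersion. Both sides are regular of the same dimension, so it is an isomorphism. It identifies the complete local rings $H^0(X,\sO_X)$ and $H^0(X',\sO_{X'})$, and Grothendieck's existence theorem gives $X\simeq X'$.
\end{proof}

\begin{lem}\label{approx}
For every germ $X$ and every $j$, there is an algebraic germ $X'$ of the same dimension with $X'_j=X_j$. In particular, every rigid germ is isomorphic to an algebraic one.
\end{lem}
\begin{proof}
Take an exact sequence $P_2\to P_1\to Q[x_0,\dots,x_N]$ of finite graded free modules whose cokernel is the homogeneous coordinate ring of $X$. By Artin approximation \cite{Art69}, we can approximate the two matrices to any order by matrices over an \'etale neighborhood of $0\in\A^d$ whose product is still zero. Let $X'$ be defined by the new equations.

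If the order is high enough, the two cokernels have isomorphic $\fn$-adic associated graded rings \cite[Section 3]{CdJ}. So at the closed points of $X'_1$, the scheme $X'$ has the same dimension and the same embedding dimension as $X$. Hence it is smooth after shrinking the neighborhood. The last assertion follows from Lemma \ref{determinacy}.
\end{proof}

We now return to characteristic $p$.

\begin{prop}\label{rigidify}
There is an integer $r=r(n)$ with the following property. Let $X\to Z$ be a Fano contraction with $Z$ affine, $\dim Z>0$, and $p$ large in terms of $n$. Let $\widehat X$ be its completion at a closed point $z$. Then there are a rigid Fano germ $\sX$ of dimension $n+r$ and functions $u_1,\dots,u_r$ on $\sX$ with $\widehat X=V(u_1,\dots,u_r)$. Every line bundle on $X$ extends to $\sX$.
\end{prop}
\begin{proof}
By Corollary \ref{unobstructed}, Lemma \ref{AR}(2), and Theorem \ref{bounded}, the module $H^1(X,T_X)$ is generated near $z$ by a bounded number $r$ of classes. Shrink $Z$ so that they generate it. These classes define a deformation of $X$ over $k[u_1,\dots,u_r]/(u)^2$. It extends to all orders because $H^2(X,T_X)=0$.

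Choose a closed embedding $X\subset\PP^N\times\A^d$ given by sections of $H$ and by functions $t_i$ vanishing at $z$. By Lemma \ref{split}, the groups $H^1(X,H)$, $H^1(X,\sO_X)$, and $H^2(X,\sO_X)$ vanish. So the embedding and all line bundles extend to all orders. Complete along $t=u=0$ and apply Grothendieck's existence theorem. We get a Fano germ $\sX\subset\PP^N_{k[[t,u]]}$ with $V(u)=\widehat X$, to which the line bundles extend.

In the sequence $0\to T_{\widehat X}\to T_{\sX}|_{\widehat X}\to\sO_{\widehat X}^{r}\to0$, the connecting map to $H^1(T_{\widehat X})$ is surjective by construction. Hence $T_{\sX}|_{\widehat X}$ has no higher cohomology. Nakayama's lemma, applied to the top nonzero cohomology group of $T_{\sX}$, shows that $\sX$ is rigid.
\end{proof}

\begin{prop}\label{limit}
Let $\sX^{(i)}$ be rigid Fano germs of a fixed dimension over fields $k_i$ whose characteristics tend to infinity. Assume that each has a nonconstant global function. Then there are a Fano contraction $X'\to Z'$ over an algebraically closed field $K$ of characteristic zero and a closed point $z'\in Z'$ with the following property. For every model of $(X',Z',z')$ over a finitely generated subring $\Lambda\subset K$, infinitely many $\sX^{(i)}$ are isomorphic to the completion at $z'$ of the reduction of this model along a homomorphism $\Lambda\to k_i$.
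\end{prop}
\begin{proof}
By Lemma \ref{approx}, the germs are algebraic. Present them as in Theorem \ref{bounded}. Then $N$ and $d$ are fixed, and for each $j$ the schemes $\sX^{(i)}_j$ are bounded.

Fix a nonprincipal ultrafilter, and let $K$ be the ultraproduct of the $k_i$. For each $j$, the equations of bounded degree of the $\sX^{(i)}_j$ define a subscheme of $\PP^N_{K[t]/(t)^j}$. These subschemes are compatible, so they come from a subscheme $\sX\subset\PP^N_{K[[t]]}$. By \L o\'s's theorem, $\sX$ is connected, and its Hilbert--Samuel function at each closed point is that of a regular local ring of the given dimension. Similarly, $\det T_{\sX}$ is ample on $\sX_1$, since its $h$-th power is $\sO(1)$ there. So $\sX$ is a Fano germ.

Lemma \ref{approx} gives an algebraic Fano germ $X'$ with $X'_{2d+2}=\sX_{2d+2}$. For almost all $i$ in the sense of the ultrafilter, the inclusion $\Lambda\subset K$ is represented by a homomorphism $\Lambda\to k_i$. For almost all $i$, the reduction of $X'$ is then smooth and has the same $(2d+2)$-nd thickening as $\sX^{(i)}$. Apply Lemma \ref{determinacy}.
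\end{proof}

\section{Kawamata--Viehweg vanishing for Fano contractions}
We first extend sections from a germ to the rigid germ containing it.

\begin{lem}\label{extension}
Let $\sX$ be a Fano germ, and let $X=V(u_1,\dots,u_r)\subset\sX$ be a regular, globally $F$-regular subscheme of codimension $r$. Choose $c$ such that $jL$ is very ample on $X$ for all $j\geq c$. Then for every line bundle $\Gamma$ on $\sX$ and every $g\in H^0(X,\Gamma)$, all sections in $g\cdot H^0(X,cL)$ extend to $\sX$.
\end{lem}
\begin{proof}
We write $L$ also for $-K_{\sX}$, and assume $g\neq0$. We show by descending induction on $j\geq c$ that $g\cdot H^0(X,jL)$ extends. For $j\gg0$ this is Serre vanishing. Assume it for $M=(j+1)L$.

Choose a large multiple $A$ of $L$ such that all sections of $K_X+A$ extend, and such that
\[
H^0(X,K_X+A)\otimes\Sym^iH^0(X,M)\to H^0(X,K_X+A+iM)
\]
is surjective for all $i\geq0$. Then $g^i\cdot H^0(X,K_X+A+iM)$ extends for all $i$.

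The extensions of $g\cdot H^0(X,M)$ define a rational map from $\sX$ to a projective space over $H^0(\sX,\sO_{\sX})$. It is defined and quasi-finite at the generic point of $X$, because $X=V(u)$ and $M$ is very ample on $X$. Hence, for some $l>0$, there is a section $w$ of $l(\Gamma+M)-A$ on $\sX$ with $w|_X\neq0$.

Let $\sigma\in H^0(X,jL)=H^0(X,K_X+M)$. By global $F$-regularity, for $e\gg0$ we have $\sigma=\Tr^e(\tau)$ for some $\tau\in H^0(X,K_X+qM)$ divisible by $w$. Now $g^l\tau/w$ is a section of $K_X+A+(q-l)M$. So
\[
g^q\tau=w\cdot g^{q-l}\cdot(g^l\tau/w)
\]
extends to a section $\varphi$ of $K_{\sX}+q(\Gamma+M)$. The section $\Tr^e((u_1\cdots u_r)^{q-1}\varphi)$ restricts to $\Tr^e(g^q\tau)=g\sigma$.
\end{proof}

We say that a germ $\sX$ has \emph{property} (V) if the following holds. Let $D$ and $\Gamma$ be line bundles, let $\fa$ be the base ideal of $\Gamma$, and let $\lambda\in\Q_{>0}$. If $D-K_{\sX}-\lambda\Gamma$ is ample and $\lct(\fa+\fm_y^j)\geq\lambda$ for all closed points $y$ and all $j$, then $H^i(\sX,D)=0$ for $i>0$.

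\begin{prop}\label{reduction}
Let $X\to Z$ be a Fano contraction over an algebraically closed field $K$ of characteristic zero, and let $z\in Z$ be a closed point. There is a model over a finitely generated ring $\Lambda\subset K$ such that the completion at $z$ of every reduction along a homomorphism $\Lambda\to k$ has property \textup{(V)}.
\end{prop}
\begin{proof}
We may replace $Z$ by an affine \'etale neighborhood of $z$. Let $W$ be the fiber over $z$, and fix a prime $\ell$.

\smallskip
\emph{Step 1: the model.}
We may assume that $H^2(W,\Q_\ell(1))$ is spanned by classes of line bundles on $X$. Indeed, over $\mathbb C$ this follows from $R^2f_*\sO_X=0$, the exponential sequence, and Artin approximation. The general case follows by the Lefschetz principle.

Choose a finitely generated group $\Pi$ of divisors on $X$ which contains $K_X$ and spans this cohomology group. The ring $\mathcal R=\bigoplus_{\Gamma\in\Pi}H^0(X,\Gamma)$ is normal, and it is finitely generated by \cite[Corollary 1.3.2]{BCHM}. Let $x_1,\dots,x_m$ be homogeneous generators. The torsor $\Spec_X\bigoplus_{\Gamma\in\Pi}\sO_X(\Gamma)$ is open in $\Spec\mathcal R$, with complement of codimension at least two. Take a projective log resolution of $\sum\operatorname{div}(x_i)$.

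Spread these data out over a ring $\Lambda$ that is smooth over $\Z[1/(\ell\cdot n!)]$. After localizing $\Lambda$, every reduction has the following properties.
\begin{enumerate}
\item[(a)] The sections of each $\Gamma\in\Pi$ are spanned by monomials in the $x_i$. Indeed, normality of $\mathcal R$ and the codimension condition persist, so the reduction of $\mathcal R$ is the ring of functions on the reduced torsor.
\item[(b)] Every line bundle on $W$ is numerically equivalent to an element of $\Pi\otimes\Q$. Indeed, by proper base change and constructibility, $\Pi$ still spans $H^2(W,\Q_\ell(1))$, and degrees on curves are rational.
\item[(c)] The log resolution remains one, and it lifts to $W_2(k)$ with its snc divisor.
\end{enumerate}

\smallskip
\emph{Step 2: the vanishing.}
Let $\sX$ be the completion of a reduction, and let $D,\Gamma,\lambda$ be as in (V). Take a small rational $\varepsilon>0$. By (b), for some divisible $l$ there is $\Gamma'\in\Pi$ with $\Gamma'\equiv l(\Gamma+\varepsilon L)$ and $\Gamma'-l\Gamma$ free. The base ideal of $\Gamma'$ contains $\fa^l$. Replacing $(\Gamma,\lambda)$ by $(\Gamma',\lambda/l)$, we may assume $\Gamma\in\Pi$.

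By (a), the pullback of $\fa$ to the log resolution is a monomial ideal with respect to the snc divisor. It is principalized by blowing up strata, and these blow-ups lift to $W_2(k)$. After completion, we get $\pi\colon Y\to\sX$ with $\fa\sO_Y=\sO_Y(-G)$, to which Theorem \ref{Hara}(1) applies.

All coefficients of $\lambda G-K_{Y/\sX}$ are at most $1$. Otherwise, take a closed point of an offending component, and a monomial valuation there with large weight on that component. It would violate the assumption on $\lct(\fa+\fm_y^j)$ for $j\gg0$. Decreasing $\lambda$ slightly, we may assume that the coefficients are less than $1$.

Let $G'$ be a small effective exceptional $\Q$-divisor with $-G'$ $\pi$-ample. Since $\pi^*\Gamma-G$ is nef, the divisor
\[
M=\pi^*(D-K_{\sX})-\lambda G-G'
\]
is ample. We have $K_Y+\lceil M\rceil=\pi^*D+N$ with $0\leq N\leq K_{Y/\sX}$. Theorem \ref{Hara}(1) and Lemma \ref{birsplit} give $H^i(\sX,D)=0$ for $i>0$.
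\end{proof}

\begin{thm}\label{KVV}
There is an integer $p(n)$ such that $R^if_*\sO_X(D)=0$ for all $i>0$ whenever $p>p(n)$ and $f,\Delta,D$ satisfy \textup{(1)} or \textup{(2)} of Theorem \ref{introKVV}.
\end{thm}
\begin{proof}
We may assume that $Z$ is affine. In case (2), $(X,(1+\varepsilon)\Delta)$ is log canonical for small $\varepsilon>0$. So by Kodaira's lemma we can add a small effective divisor to $\Delta$ and reduce to case (1). Multiplying by $\A^1$, we may also assume $\dim Z>0$.

Suppose that there are counterexamples in arbitrarily large characteristic. In each, choose a closed point $z$ in the support of a nonzero higher direct image, and take $\widehat X\subset\sX$ as in Proposition \ref{rigidify}. The germs $\sX$ all have dimension $n+r(n)$. By Propositions \ref{limit} and \ref{reduction}, one of them has property (V). Fix this one.

Write $m\Delta=\operatorname{div}(g)$ for a section $g$ of a line bundle $\Gamma_0$, and extend $\Gamma_0$ and $D$ to $\sX$. Let $c$ be as in Lemma \ref{extension}. For $l>0$, put $\Gamma=l\Gamma_0+cL$ and $\lambda=1/(lm)$. Ampleness can be tested on the closed fiber, so $D-K_{\sX}-\lambda\Gamma$ is ample for $l\gg0$.

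Let $\fa$ be the base ideal of $\Gamma$. By Lemma \ref{extension} applied to $g^l$, the ideal $\fa\sO_{\widehat X}$ contains $\sO_{\widehat X}(-lm\Delta)$. Since $(X,\Delta)$ is log canonical, Theorem \ref{Zhu} gives $\lct(\fa+\fm_y^j)\geq\lambda$ for all closed points $y\in\sX$ and all $j$.

By (V), $H^i(\sX,D)=0$ for $i>0$. The Koszul complex of $u_1,\dots,u_r$ then gives $H^i(\widehat X,D)=0$ for $i>0$. This contradicts the choice of $z$.
\end{proof}

We enlarge $p(n)$ so that Theorems \ref{GFR} and \ref{bounded} also hold for $p>p(n)$.

\begin{cor}\label{global}
Let $f\colon X\to Z$ be a Fano contraction of projective varieties with $d=\dim Z>0$ and $p>p(n)$. Let $D$ be a nef Cartier divisor.
\begin{enumerate}
\item If $D$ is big, then $H^i(X,-D)=0$ for $i\leq n-d$.
\item If $d=1$ and $\rho(X/Z)=1$, then $H^i(X,-D)=0$ for $i<\nu(X,D)$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) By Theorem \ref{KVV}, $H^j(X,K_X+D)=H^j(Z,f_*\sO_X(K_X+D))$. By Serre duality, it remains to show that this vanishes for $j=d$. Kodaira's lemma and Fujita vanishing give $E\geq0$ such that, for all $q\gg0$, the divisor $qD-E$ is ample and $H^d(X,K_X+qD-E)=0$. By Theorem \ref{GFR}, for $e\gg0$ the trace
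\[
F^e_*f_*\sO_X(K_X+qD-E)\to f_*\sO_X(K_X+D)
\]
is locally split, and hence surjective. The source has vanishing $H^d$ by Theorem \ref{KVV} and the choice of $E$. So does the target, as $H^d(Z,-)$ is right exact.

(2) If $D$ is numerically trivial over $Z$, then $\nu(X,D)\leq1$ by the Hodge index theorem, and the assertion is clear. Otherwise $D$ is $f$-ample, so Theorem \ref{KVV} gives $H^i(X,-D)=0$ for $i\leq n-2$. If $\nu(X,D)=n$, the remaining degree is covered by (1).
\end{proof}

\begin{rem}
Over a surface, the range in Corollary \ref{global}(1) cannot be improved for any $p$. If $Z$ is one of Raynaud's surfaces \cite{Ray78} and $X=\PP^{n-2}\times Z$, then $H^{n-1}(X,-D)\neq0$ for some ample $D$ by the K\"unneth formula.
\end{rem}

\end{document}
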